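# Convergence of the Mayer series of the two-dimensional Yukawa gas for all β < 8π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Benfatto's conjecture: for every β < 8π, the Mayer series of the two-dimensional Yukawa gas has a positive radius of convergence once finitely many even coefficients are removed. In finite volume we show that the renormalized partition function is entire, of order at most 8π/(8π−β). We also construct the massive sine-Gordon field on ℝ² for all β < 8π, with the Osterwalder–Schrader axioms and a mass gap at small coupling. The proof uses a factorization analogous to that of Keller's Euclidean Epstein–Glaser renormalization, both at fixed order and for the full S-matrix.

## 1. Introduction

Fix $0<\beta<8\pi$ and put
$$\theta=\beta/4\pi,\qquad \alpha=2-\theta,\qquad \mathcal D=\{n\ge2\text{ even}:\alpha n\le2\}.$$
Let $v(x)=K_0(|x|)/2\pi$ be the kernel of $(1-\Delta)^{-1}$ on $\mathbb R^2$. For a potential $u$, a field $\varphi$ and distinct points $x=(x_1,\dots,x_n)$, the Ursell function summed over charges is
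$$U^u_n(x;\varphi)=\sum_{\sigma\in\{\pm1\}^n}e^{i\sum_j\sigma_j\varphi(x_j)}\sum_{G}\prod_{jk\in G}\big(e^{-\beta\sigma_j\sigma_ku(x_j-x_k)}-1\big),$$
where $G$ runs over connected graphs on $\{1,\dots,n\}$. The Mayer coefficients are
$$b_n=\frac1{n!}\int U_n^v(0,x_2,\dots,x_n;0)\,dx_2\cdots dx_n .$$

Neutral clusters of $2k$ charges collapse at $\beta_{2k}=8\pi(1-1/2k)$. For $\beta_{2k}\le\beta<\beta_{2k+2}$ we have $\mathcal D=\{2,4,\dots,2k\}$. Benfatto [Be] posed the problem of showing that $\sum_{n\notin\mathcal D}b_nz^n$ has a positive radius of convergence. It is formulated as an open conjecture in [KM].

### Previous results

**Convergence.** The series converges for $\beta<4\pi$ [Be], for $\beta<16\pi/3$ [BK], and for $\beta<6\pi$ [KM, BB]. A conditional argument for larger $\beta$ is in [GuMa].

Dimock and Hurd [DH1] stated analyticity at small coupling for all $\beta<8\pi$ in finite volume, with volume-uniform bounds in the massive case. That paper contains an error. The corrected treatment [DH2] studies the ultraviolet problem with an infrared cutoff. On the status of both papers see [BRV, §1] and [Pe, §1.1].

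**The full range at real coupling.** Ultraviolet stability is due to [BGN, NRS]. Finite-volume measures are constructed in [Pe, BRV], and bounds at each fixed order are proved in [Me, BRV]. Radu [Ra] proves a log-Sobolev inequality, uniform in the volume at small coupling.

**Infinite volume.** The Osterwalder–Schrader (OS) axioms are known at small coupling for $\beta<6\pi$ [GuMe].

### Results

In §2 we write $v(x)=\frac1{2\pi}\int_0^\infty a(s)w(|x|/s)\frac{ds}s$, where $w(|x|)$ is positive definite and supported in the unit disc, and $a$ decreases from $1$ to $0$. A *cutoff* is a measurable function $0\le c\le a$ with $\int_0^\infty c(s)\frac{ds}s<\infty$. Replacing $a$ by $c$ defines a bounded potential $v_c$. Removing the cutoff means $c\to a$ pointwise. For example, $c(s)=a(s)-a(s/\varepsilon)$ gives the Pauli–Villars potential $v(x)-v(x/\varepsilon)$.

For a bounded, compactly supported, complex activity $g$, set
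$$Z^c(g,\varphi)=\sum_{n\ge0}\frac1{n!}\sum_\sigma\int e^{-\beta\sum_{j<k}\sigma_j\sigma_kv_c(x_j-x_k)}\prod_jg(x_j)e^{i\sigma_j\varphi(x_j)}\,dx,$$
$$S^c(g,\varphi)=Z^c(g,\varphi)\exp\Big(-\sum_{n\in\mathcal D}\frac1{n!}\int U_n^{v_c}(x;0)\,g^{\otimes n}(x)\,dx\Big).$$
In the language of [Ke], $Z^c$ is the Euclidean S-matrix of $2\int g\cos\varphi$ with propagator $\beta v_c$.

Throughout, $\Lambda$ is a finite union of unit lattice squares and $|\Lambda|$ is its area. Let
$$\mathcal F=\{\varphi\in C^1(\mathbb R^2;\mathbb C):|\operatorname{Im}\varphi|\le1,\ |\nabla\operatorname{Im}\varphi|\le1\}.$$
The constants $R,C>0$ in the theorems depend only on $\beta$.

**Theorem 1 (Benfatto's conjecture).** For $n\notin\mathcal D$, the integral defining $b_n$ converges absolutely and $|b_n|\le CR^{-n}$. For all $c$, $\Lambda$ and complex $|z|<R$, we have $Z^c(z1_\Lambda,0)\ne0$ and
$$|\log S^c(z1_\Lambda,0)|\le C|\Lambda|.$$
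As $c\to a$ and $\Lambda\uparrow\mathbb R^2$ through squares, $|\Lambda|^{-1}\log S^c(z1_\Lambda,0)\to\sum_{n\notin\mathcal D}b_nz^n$.

**Theorem 2 (the S-matrix is entire).** Let $g$ be supported in $\Lambda$, let $M=\|g\|_\infty$ and let $\varphi\in\mathcal F$. For every cutoff,
$$\log|S^c(g,\varphi)|\le C|\Lambda|\Big(1+M^{2/\alpha}\ell(M)+\sup_\Lambda|\nabla\varphi|^2\Big),$$
where $\ell(M)=\log(2+M)$ if $2/\alpha$ is an even integer and $\ell=1$ otherwise. As $c\to a$, the functions $z\mapsto S^c(zg,\varphi)$ converge locally uniformly on $\mathbb C$ to an entire function of order at most $2/\alpha=8\pi/(8\pi-\beta)$.

Away from the thresholds, Cauchy's estimate therefore bounds the $n$-th derivative at $z=0$ by $A^nn^{\beta n/8\pi}$ for some $A=A(\beta,g,\varphi)$. Such bounds were known below the first collapse, $\beta<4\pi$; see [JSW], and [BR] for the Lorentzian S-matrix.

For real $g$, let $\mu_{c,g}$ be the law of the Gaussian field $\Phi$ of covariance $\beta v_c$, reweighted by $\exp(2e^{\beta v_c(0)/2}\int g\cos\Phi)$. Convergence of measures means convergence of finite-dimensional distributions and moments.

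**Theorem 3 (the field on ℝ²).**

(a) Let $z\in(-R,R)$. As $c\to a$ and $1_\Omega\to1$ a.e. along bounded sets, $\mu_{c,z1_\Omega}$ converges to a measure $\mu_z$ on $\mathcal S'(\mathbb R^2)$. It satisfies the OS axioms, has a mass gap, and is non-Gaussian for $z\neq0$. Its Schwinger functions are given by their convergent perturbation series.

(b) For every $z>0$ the limit exists, taking first $c\to a$ and then $\Omega\uparrow\mathbb R^2$ through discs. It satisfies the OS axioms except possibly clustering.

### Method

Keller [Ke] replaces the causality axiom of Epstein and Glaser by *Euclidean causality*: the $n$-fold product factorizes when its arguments split into separated groups. Lower orders then determine it off the thin diagonal, and a scaling degree governs its extension. Two steps of our proof resemble this scheme.

In §3 we run an induction over splittings, with no control on how the constants depend on $n$. The neutral vacuum term has scaling degree at most $n\theta$, and the diagonal has codimension $2n-2$. This comparison produces $\mathcal D$.

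In §4 we apply factorization to the full S-matrix, scale by scale. Halving the radius of analyticity gains $2^{-N}$ on all orders above $N$, and §3 controls the first $N$ orders. One sufficiently large $N$ works at every scale.

We also use standard tools:

- the Polchinski equation for Ursell functions [BK];
- cancellation by charge conjugation [CHS, Me, BRV];
- complex shifts for charged terms [DH2];
- finite-range decompositions [BGM];
- polymers and large-field weights [BY].

Combining high-order perturbation theory with crude remainder bounds goes back to [BGN].

## 2. Scale decomposition

Let
$$w(t)=(1-t)_+^8(32t^3+25t^2+8t+1),\qquad a(s)=\frac1{11!}\int_s^\infty y^6(y^2-s^2)^{5/2}e^{-y}dy .$$
Wendland's function $w(|x|)$ is $C^6$ and positive definite on $\mathbb R^2$ [We]. The function $a$ is decreasing, $a(0)=1$, and $a(s)\le Ce^{-s/2}$. We claim that
$$K_0(t)=\int_0^\infty a(s)w(t/s)\frac{ds}s.$$
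Put $D=-t^{-1}d/dt$. Then
$$D^3w=22176(1-t)_+^5,\qquad D^3K_0=t^{-3}K_3(t)=\frac1{15}\int_1^\infty e^{-tu}(u^2-1)^{5/2}du .$$
Substitute $y=su$ in $a$, and use $\int(s-t)_+^5e^{-us}ds=120u^{-6}e^{-ut}$ and $22176\cdot120/11!=1/15$. The two sides of the claim then have the same image under $D^3$. They are equal because both vanish at infinity with their derivatives.

**We assume in the estimates that $c$ vanishes near $0$.** All constants are independent of $c$. The estimates extend to any cutoff, because the potentials of $c1_{[\varepsilon,\infty)}$ converge uniformly to $v_c$. Bounds on logarithms pass to the limit by Vitali's theorem.

For $0\le s\le r\le\infty$, let $\zeta_{s,r}$ be the centred Gaussian field with covariance
$$\Gamma_{s,r}(x)=2\theta\int_s^rc(u)w(|x|/u)\frac{du}u .$$
Its paths lie in $H^3_{\rm loc}\subset C^1$. Put $\lambda(r)=e^{\Gamma_{r,\infty}(0)/2}$ and $\bar r=\min(r,1)$. Then $\Gamma_{0,\infty}=\beta v_c$, $\lambda(\infty)=1$, and $\Gamma_{s,r}(x)=0$ for $|x|\ge r$. For $s>0$,
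$$|\partial^\nu\Gamma_{s,r}|\le Cs^{-|\nu|}\quad(1\le|\nu|\le6),\qquad \lambda(s)/\lambda(r)\le C(\bar r/\bar s)^\theta. \tag{1}$$

An *$r$-block* is a closed square of the lattice $r\mathbb Z^2$. We identify a finite set $X$ of blocks with its union and write $|X|$ for the number of blocks. Sets *touch* if they intersect. Define
$$N_r(X,\varphi)=\sum_{B\in X}r^2\sup_B|\nabla\varphi|^2 .$$

**Lemma 4.** There is $\kappa\in(0,1]$ such that, for $0<r\le r'\le\infty$,
$$\mathbb E\,e^{2\kappa N_r(X,\zeta_{r,r'})}\le2^{|X|}.$$
The same bound holds with $\sum_iN_r(X_i,\zeta_i)$ in the exponent, if the $X_i$ partition $X$ and $\operatorname{Cov}(\zeta_i,\zeta_j)=t_{ij}\Gamma_{r,r'}$ for a positive semidefinite matrix $t$ with unit diagonal.

*Proof.* We use only $c\le1$, so we may rescale to $r=1$. By Sobolev's inequality, $N_1(X,\zeta)\le C\|\xi\|^2_{L^2(X)}$, where $\xi=(\partial^\nu\zeta)_{1\le|\nu|\le3}$.

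The covariance operator $T$ of $\xi$ on $L^2(X)$ has trace at most $C|X|$, by (1). Since $\hat w(p)\le C(1+|p|)^{-6}$, we have $\hat\Gamma_{1,r'}(p)\le C|p|^{-2}(1+|p|)^{-4}$, so $\|T\|\le C$. For $4\varepsilon\|T\|\le1$,
$$\mathbb Ee^{\varepsilon\|\xi\|^2}=\det(1-2\varepsilon T)^{-1/2}\le e^{2\varepsilon\operatorname{tr}T}.$$
This proves the first claim.

For the second, write $t_{ij}=\langle e_i,e_j\rangle$ with unit vectors $e_i$. The new covariance is the compression of $T\otimes1$ by the isometry $f\mapsto\sum_i1_{X_i}f\otimes e_i$. It has the same trace as $T$ and no larger norm. ∎

## 3. Bounds at fixed order

Fix distinct points $(x_j)_{j\in I}$ with $|I|=n$, one of which is called $x_1$. Put
$$[\varphi]=\max_{j\ne k}\frac{|\varphi(x_j)-\varphi(x_k)|}{|x_j-x_k|},\qquad|\varphi|_r=\max_j|\varphi(x_j)|+\bar r[\varphi],$$
with $[\varphi]=0$ if $n=1$. By (1), each moment of $\bar s[\zeta_{s,r}]$ is bounded uniformly in the points and in $s,r$.

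Let $U_{I,r}(\varphi)=U_{n,r}(x;\varphi)$ be the joint cumulant of the variables $2\lambda(0)\cos(\varphi+\zeta_{0,r})(x_j)$, $j\in I$. It equals $\lambda(r)^nU_n^{u}(x;\varphi)$ with $u=\Gamma_{0,r}/\beta$. It is even in $\varphi$, and it vanishes if the points split into two groups at distance at least $r$.

Gaussian moments solve a heat equation in $r$, so cumulants solve the Polchinski equation. For $n\ge2$ its integrated form is
$$U_{I,r}(\varphi)=\int_0^r\mathbb E\,Q_{I,s}(\varphi+\zeta_{s,r})\frac{ds}s,\qquad Q_{I,s}=\theta c(s)\sum_{\emptyset\ne J\subsetneq I}\mathbb E\big[D_\eta U_{J,s}\,D_\eta U_{I\setminus J,s}\big].\tag2$$
Here $\eta$ is Gaussian with covariance $w(|x-y|/s)$, and $D_\eta$ is the derivative in direction $\eta$.

These functions are trigonometric polynomials in the $\varphi(x_j)$. A superscript $q$ denotes the part of total charge $q$, which is multiplied by $e^{iqt}$ when a constant $t$ is added to $\varphi$.

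Define majorants, independent of the cutoff, by $W_{I,r}=1$ for $n=1$ and, for $n\ge2$,
$$A_{I,s}=a(s)\sum_{\emptyset\neq J\subsetneq I}W_{J,s}W_{I\setminus J,s}\,1_{\operatorname{dist}(x_J,x_{I\setminus J})<s},\qquad W_{I,r}=\int_0^r(\bar r/\bar s)^{(n-1)\theta}A_{I,s}\frac{ds}s .$$
Then $A_{I,s}$ is supported on configurations of diameter at most $ns$. Let $\|\cdot\|_1$ be the $L^1$ norm in all points but one. Induction on $n$, using $\theta<2$, gives
$$\|A_{I,s}\|_1\le C_na(s)s^2\bar s^{\,2n-4},\qquad\|W_{I,r}\|_1\le C_n\bar r^{\,2n-2}.\tag3$$

**Proposition 5.** For all $n$ and $h$ there is $C_{n,h}$ such that, if $0<r\le\infty$ and $|\operatorname{Im}\varphi|_r\le h$, then
$$|U^q_{I,r}(\varphi)-1_{q=0}U^0_{I,r}(0)|\le C_{n,h}\lambda(r)^nW_{I,r}(1+\bar r[\varphi])^n,\tag4$$
and, for $n\ge2$ and $r<\infty$,
$$|Q^q_{I,r}(\varphi)|\le C_{n,h}\lambda(r)^nA_{I,r}(1+\bar r[\varphi])^n.\tag5$$

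*Proof.* We induct on $n$, for all $h$ at once. For $n=1$ we have $U_{I,r}=2\lambda(r)\cos\varphi(x_1)$, and (4) is clear.

Let $n\ge2$. Apply (4) to a proper subset $J$, with $h+1$ in place of $h$. Cauchy's estimate with radius $1/|\eta|_s$ gives
$$|D_\eta U_{J,s}^q(\varphi)|\le C|\eta|_s\lambda(s)^{|J|}W_{J,s}(1+\bar s[\varphi])^{|J|}.$$
The subtracted constant does not contribute to the derivative. We have $\mathbb E|\eta|_s^2\le C_n$, and the term $J$ in (2) vanishes if $\operatorname{dist}(x_J,x_{I\setminus J})\ge s$. This proves (5).

To prove (4), put $\zeta=\zeta_{s,r}$, $\Gamma=\Gamma_{s,r}$ and $F(\varphi)=\mathbb EQ^q_{I,s}(\varphi+\zeta)$. We may assume the points have diameter at most $ns$.

*Charged terms.* Let $q\ne0$. Extracting $e^{iq\zeta(x_1)}$ and shifting the Gaussian gives
$$F(\varphi)=e^{-q^2\Gamma(0)/2}\,\mathbb E\,Q^q_{I,s}\big(\varphi+\zeta-\zeta(x_1)+iq\psi\big),\qquad\psi=\Gamma(\cdot-x_1)-\Gamma(0).$$
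By (1), $|\psi|_s\le C_n$. Also $e^{-q^2\Gamma(0)/2}\le\lambda(r)/\lambda(s)$. Hence (5) and (1) give
$$|F(\varphi)|\le C\lambda(r)^n(\bar r/\bar s)^{(n-1)\theta}A_{I,s}(1+\bar r[\varphi])^n.\tag6$$

*Neutral terms.* For $q=0$, the function $F$ is even and invariant under constant shifts. By (5), on each strip $|\operatorname{Im}\varphi|_s\le h'$,
$$|F(\varphi)|\le C\lambda(s)^nA_{I,s}(1+\bar s[\varphi])^n.\tag7$$
We claim that
$$|F(\varphi)-F(0)|\le C\lambda(s)^nA_{I,s}(\bar s/\bar r)^2(1+\bar r[\varphi])^n.\tag8$$
Put $t=s[\varphi]$. If $s>1$ or $t>1$, then (8) follows from (7), since $n\ge2$. The case $t=0$ is trivial. Otherwise, consider the even entire function $\tau\mapsto F(\tau(\varphi-\varphi(x_1)))$. By (7) with $h'=n+1$, it is bounded by $C\lambda(s)^nA_{I,s}$ on $|\tau|\le1/t$. The Schwarz lemma gains a factor $t^2$, which proves (8).

Since $n\theta-2\le(n-1)\theta$, the right side of (8) is bounded by that of (6). Integrating in $s$ proves (4). ∎

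Put $\hat U_{n,r}(x;\varphi)=U_{n,r}(x;\varphi)-1_{n\in\mathcal D}U_{n,r}(x;0)$.

**Corollary 6.**

(a) There are translation-invariant functions $\hat W_{n,r}$, independent of $c$, such that for $\varphi\in\mathcal F$,
$$|\hat U_{n,r}(x;\varphi)|\le\hat W_{n,r}(x)(1+\bar r[\varphi])^n,\qquad\|\hat W_{n,r}\|_1\le C_n\bar r^{\,\alpha n-2}.$$

(b) For $n\in\mathcal D$, $0<r\le1$ and $r\le r'\le\infty$,
$$\|U_{n,r'}(\cdot\,;0)-U_{n,r}(\cdot\,;0)\|_1\le Cr^{\alpha n-2}\big(1+1_{\alpha n=2}\log(\bar r'/r)\big).$$

*Proof.* (a) By (3) and (4), only $U^0_{I,r}(0)$ for $n\notin\mathcal D$ remains to be bounded. It vanishes for odd $n$. For even $n$, (7) bounds it by $C\int_0^r\bar s^{-n\theta}A_{I,s}\frac{ds}s$. This has the required norm because $\alpha n>2$.

(b) By (2), the difference equals
$$\mathbb E\big[U_{I,r}(\zeta_{r,r'})-U_{I,r}(0)\big]+\int_r^{r'}\mathbb EQ_{I,s}(\zeta_{s,r'})\frac{ds}s.$$
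By (3)–(5), its norm is at most $Cr^{\alpha n-2}+C\int_r^{\bar r'}s^{\alpha n-2}\frac{ds}s+C$. ∎

## 4. From fixed order to all orders

Define
$$P_r(g)=\sum_{n\in\mathcal D}\frac1{n!}\int U_{n,r}(x;0)g^{\otimes n}dx,\qquad S_r(g,\varphi)=e^{-P_r(g)}\,\mathbb E\,e^{2\lambda(0)\int g\cos(\varphi+\zeta_{0,r})}.$$
Then $S_\infty=S^c$. The function $S_r(zg,\varphi)$ is entire in $z$, and near $z=0$,
$$\log S_r(zg,\varphi)=\sum_{n\ge1}\frac{z^n}{n!}\int\hat U_{n,r}(x;\varphi)g^{\otimes n}dx.\tag9$$
For $r\le r'$,
$$S_{r'}(g,\varphi)=e^{P_r(g)-P_{r'}(g)}\,\mathbb E\,S_r(g,\varphi+\zeta_{r,r'}).\tag{10}$$
Since $\Gamma_{0,r}$ has range $r$, an analogue of Euclidean causality holds in the exact form
$$S_r(g_1+g_2,\varphi)=S_r(g_1,\varphi)S_r(g_2,\varphi)\quad\text{if }\operatorname{dist}(\operatorname{supp}g_1,\operatorname{supp}g_2)\ge r.\tag{11}$$

For a finite set $X$ of $r$-blocks, put
$$K_r(X;g,\varphi)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}S_r(g1_Y,\varphi).$$
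Equivalently, $S_r(g1_Y,\varphi)=\sum_{X\subset Y}K_r(X;g,\varphi)$ for all $Y$. The function $K_r(X)$ depends only on the restrictions of $g$ and $\varphi$ to $X$. By (11), it is the product of its values on the connected components of $X$.

**Proposition 7.** For every sufficiently small $\delta>0$ there is $\rho\in(0,1]$ such that, if $0<r\le1$, $\|g\|_\infty\le\rho r^{-\alpha}$ and $\varphi\in\mathcal F$, then
$$|K_r(X;g,\varphi)|\le\delta^{|X|}e^{\kappa N_r(X,\varphi)}.$$

*Proof.* Fix an integer $L\ge32$ with $L^\alpha\ge4$. Let $\delta<1$ satisfy $(1+2\sqrt\delta)^{L^2}\le4/3$. We will choose an integer $N$ depending on $\delta$, and then $\rho$. Put
$$r_j=rL^{-j},\qquad\rho_j=2^j\rho r^{-\alpha},\qquad\kappa_j=2^{-j}\kappa,\qquad G_j(X,\varphi)=e^{\kappa_jN_{r_j}(X,\varphi)}.$$
Then
$$\rho_jr_j^\alpha\le2^{-j}\rho,\qquad\rho_jr_j^\alpha\kappa_j^{-1/2}\le\rho\kappa^{-1/2}.\tag{12}$$
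We prove by downward induction on $j$ that
$$|K_{r_j}(X;g,\varphi)|\le\delta^{|X|}G_j(X,\varphi)\quad\text{for all }X,\ \|g\|_\infty\le\rho_j,\ \varphi\in\mathcal F.\tag{H$_j$}$$
The proposition is (H$_0$).

*Initial scale.* For large $j$, the cutoff vanishes on $(0,r_j]$. Then $P_{r_j}=0$ and $K_{r_j}(X)=\prod_{B\in X}(e^{V_B}-1)$, where $|V_B|\le2e\lambda(0)\rho_jr_j^2\to0$. So (H$_j$) holds for all sufficiently large $j$. Only this starting index depends on $c$.

Now assume (H$_j$) with $j\ge1$, and let $\|g\|_\infty\le\rho_{j-1}=\rho_j/2$. Write $\bar X$ for the set of $r_{j-1}$-blocks that contain a block of $X$.

*Step 1: an improved bound on the smaller disc.* We claim that
$$|K_{r_j}(X;g,\varphi)|\le\delta^{|X|/2+|\bar X|}G_j(X,\varphi).\tag{13}$$
By factorization, it suffices to treat connected nonempty $X$.

Suppose $|X|\ge16$. A walk around a spanning tree visits all blocks of $X$ and has at most $2|X|$ terms. Any $L$ consecutive terms lie in at most four $r_{j-1}$-blocks. Thus $|\bar X|\le8|X|/L+4\le|X|/2$, and (13) follows from (H$_j$).

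Suppose $|X|<16$, and write $K_{r_j}(X;zg,\varphi)=\sum_{n\ge1}k_nz^n$. The hypothesis (H$_j$) applies for $|z|\le2$, so
$$|k_n|\le2^{-n}G_j(X,\varphi).$$
Choose $N$ with $2^{-N}\le\delta^{24}/2$.

Any two points $x,y\in X$ are joined inside $X$ by a path of length at most $C|x-y|$. Therefore $r_j[\varphi]\le CN_{r_j}(X,\varphi)^{1/2}$ for configurations in $X$. Exponentiating (9), and using Corollary 6(a) and (12), we obtain
$$|k_n|\le C_n(\rho_jr_j^\alpha)^n\big(1+N_{r_j}(X,\varphi)^{1/2}\big)^n\le C_n'(\rho\kappa^{-1/2})^nG_j(X,\varphi).$$
The constants $C_n'$ do not depend on $j$, $r$ or $c$. Choose $\rho$ so small that $\sum_{n\le N}C_n'(\rho\kappa^{-1/2})^n\le\delta^{24}/2$. Then $\sum_n|k_n|\le\delta^{24}G_j$. This implies (13), since $|X|/2+|\bar X|\le24$.

*Step 2: integration.* Let $\zeta=\zeta_{r_j,r_{j-1}}$. For a set $Y$ of $r_{j-1}$-blocks,
$$\mathbb ES_{r_j}(g1_Y,\varphi+\zeta)=\sum_{Y'\subset Y}K'(Y'),\qquad K'(Y')=\sum_{X:\bar X=Y'}\mathbb EK_{r_j}(X;g,\varphi+\zeta).$$
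Real shifts preserve $\mathcal F$, and $N_{r_j}(X,\varphi)\le N_{r_{j-1}}(\bar X,\varphi)$. Since $2\kappa_j=\kappa_{j-1}$, Lemma 4 gives
$$\mathbb EG_j(X,\varphi+\zeta)\le2^{|X|}G_{j-1}(\bar X,\varphi).$$
By (13),
$$|K'(Y')|\le\delta^{|Y'|}\big((1+2\sqrt\delta)^{L^2}-1\big)^{|Y'|}G_{j-1}(Y',\varphi)\le(\delta/3)^{|Y'|}G_{j-1}(Y',\varphi).$$

*Step 3: the counterterm.* Sort configurations by the set $T$ of $r_{j-1}$-blocks they occupy. This gives
$$(P_{r_j}-P_{r_{j-1}})(g1_Y)=\sum_{T\subset Y}p(T).$$
Here $p(T)=0$ unless $T$ is connected and $1\le|T|\le2/\alpha$. By Corollary 6(b) and (12), $|p(T)|\le C\rho$. Expand
$$\prod_{T\subset Y}e^{p(T)}=\sum_{Y''\subset Y}K''(Y''),$$
where $K''(Y'')$ is the sum of $\prod_T(e^{p(T)}-1)$ over families of distinct such sets $T$ with union $Y''$. There are at most $2^{C|Y''|}$ families, and each has at least $\alpha|Y''|/2$ members. For small $\rho$,
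$$|K''(Y'')|\le2^{C|Y''|}(C\rho)^{\alpha|Y''|/2}\le(\delta/3)^{|Y''|}.$$

By (10), $K_{r_{j-1}}(Y)=\sum_{Y'\cup Y''=Y}K'(Y')K''(Y'')$. Its modulus is at most $(2\delta/3+\delta^2/9)^{|Y|}G_{j-1}(Y,\varphi)$. This proves (H$_{j-1}$). ∎

## 5. Proof of Theorem 2

Take $\delta,\rho$ from Proposition 7, and let $1/r$ be the least positive integer with $M\le\rho r^{-\alpha}$. Then $\Lambda$ is a union of $r$-blocks and $r^{-2}\le C(1+M^{2/\alpha})$. By (10), Proposition 7 and Lemma 4,
$$|S^c(g,\varphi)|\le e^{|P_\infty(g)-P_r(g)|}\,(1+2\delta)^{|\Lambda|/r^2}\,e^{2\kappa|\Lambda|\sup_\Lambda|\nabla\varphi|^2}.$$
By Corollary 6(b), $|P_\infty(g)-P_r(g)|\le C|\Lambda|r^{-2}\ell(M)$. This proves the bound.

As $c\to a$, $U_n^{v_c}\to U_n^v$ at distinct points. By Corollary 6(a) and dominated convergence, every coefficient in (9) with $r=\infty$ converges. Hence so does every Taylor coefficient of $S^c(zg,\varphi)$. The uniform bound then gives locally uniform convergence on $\mathbb C$. ∎

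The same argument allows $g$ and $\varphi\in\mathcal F$ to vary with $c$, provided they converge a.e. and $\|g\|_\infty$, $\operatorname{supp}g$ and $\sup|\nabla\varphi|$ stay bounded.

## 6. Large distances and proof of Theorem 1

In this section blocks have side $1$, and $\|\varphi\|_{C^1}=\sup|\varphi|+\sup|\nabla\varphi|$. We use two standard results.

**Tree formula** [BK, AR]. Let $\zeta$ be Gaussian with covariance $\Gamma$. The joint cumulant of $F_1(\zeta),\dots,F_m(\zeta)$ equals
$$\sum_T\int\pi_T(dt)\,\mathbb E_t\Big[\prod_{ij\in T}\Delta_{ij}\prod_iF_i(\zeta_i)\Big],\qquad\Delta_{ij}=\iint\Gamma(x-y)\frac{\delta}{\delta\zeta_i(x)}\frac\delta{\delta\zeta_j(y)}.$$
Here $T$ runs over trees on $\{1,\dots,m\}$, and $\pi_T$ is a probability measure on positive semidefinite matrices with unit diagonal. Under $\mathbb E_t$, $\operatorname{Cov}(\zeta_i,\zeta_j)=t_{ij}\Gamma$. We need the formula only for exponentials $e^{i\sum\sigma_k\zeta(x_k)}$ and their superpositions. At fixed cutoff our superpositions converge absolutely, with all moments of the particle number.

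**Cluster expansion** [KP, Ue]. Suppose weights $\nu(X)\ge0$ on finite nonempty sets of blocks satisfy
$$\sup_B\sum_{X\ni B}\nu(X)e^{|X|}\le1/9 .$$
This implies the Kotecký–Preiss condition $\sum_{X'\text{ touching }X}\nu(X')e^{|X'|}\le|X|$. If $|\omega|\le\nu$, the sum of $\prod\omega(X)$ over families of pairwise non-touching subsets of $\Lambda$ is the exponential of its cluster series. For the weights $\nu$, the sum of the absolute values of the cluster terms containing a given block is at most $1$.

**Proposition 8.** There is $\rho>0$ such that, for compactly supported $g$ with $\|g\|_\infty\le\rho$ and for $\|\varphi\|_{C^1}<1/2$,
$$S^c(g,\varphi)=\exp\Big(P_1(g)-P_\infty(g)+\sum_YF_Y(g,\varphi)\Big).$$
Each $F_Y$ is holomorphic and depends only on the restrictions of $g,\varphi$ to the finite set of blocks $Y$. It vanishes if $g=0$ a.e. on some block of $Y$. With $\|F_Y\|$ the supremum over such $g$ and $\varphi$,
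$$\sup_B\sum_{Y\ni B}e^{\operatorname{diam}Y/8}\|F_Y\|\le1.\tag{14}$$

*Proof.* Let $\zeta=\zeta_{1,\infty}$. For $X$ with components $X_1,\dots,X_m$, let $\omega(X)$ be the joint cumulant of the $K_1(X_i;g,\varphi+\zeta)$. By the moment–cumulant formula, $\mathbb ES_1(g,\varphi+\zeta)$ is the sum of $\prod\omega(X)$ over families of pairwise non-touching sets. We bound $\omega$ by the tree formula.

Let $(\chi_p)_{p\in\mathbb Z^2}$ be a smooth partition of unity by translates, with $\chi_p$ supported in $p+(-1,1)^2$. Let $V(X)$ be the set of corners of blocks of $X$. Then $\chi_X=\sum_{p\in V(X)}\chi_p$ equals $1$ on $X$, and the sets $V(X_i)$ are disjoint.

In $\Delta_{ij}$, insert $\sum\chi_p(x)\chi_{p'}(y)$, summed over $p\in V(X_i)$ and $p'\in V(X_j)$. By the finite range property,
$$\chi_p(x)\Gamma_{1,\infty}(x-y)\chi_{p'}(y)=\mathbb E\big[(\chi_p\eta)(x)(\chi_{p'}\eta)(y)\big],$$
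where $\eta=\zeta_{d,\infty}$ and $d=\max(1,|p-p'|-3)$. Take an independent $\eta$ for each edge. Sobolev's inequality and the decay of $a$ give
$$\mathbb E\|\chi_p\eta\|_{C^1}^2\le Ce^{-|p-p'|/2},$$
and likewise for $p'$.

Each edge now produces two directional derivatives. Estimate the one in direction $f$ by Cauchy's formula with radius $\varepsilon_0e^{-|p-p'|/8}/\|f\|_{C^1}$. Distinct edges carry distinct pairs $\{p,p'\}$, and each point lies in the support of at most four $\chi_p$. So for a small absolute constant $\varepsilon_0$, the total perturbation of each field $\zeta_i$ has $C^1$ norm at most $1/2$.

On these circles, Proposition 7 bounds the $i$-th factor by $(e^{2}\delta)^{|X_i|}e^{2\kappa N_1(X_i,\zeta_i)}$. After averaging over $\eta$, each edge contributes at most $Ce^{-|p-p'|/4}$. Lemma 4 gives
$$|\omega(X)|\le(2e^2\delta)^{|X|}\sum_T\prod_{ij\in T}\ \sum_{p\in V(X_i),\,p'\in V(X_j)}Ce^{-|p-p'|/4}.$$
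Replace corners by blocks, and add a fixed spanning tree of touching blocks in each component. Then
$$|\omega(X)|\le\bar\omega(X):=(C\delta)^{|X|}\sum_\tau\prod_{BB'\in\tau}e^{-\operatorname{dist}(B,B')/4},$$
where $\tau$ runs over trees on the blocks of $X$.

For each such tree, $\operatorname{diam}X\le\sqrt2|X|+\sum_{BB'\in\tau}\operatorname{dist}(B,B')$. By Cayley's formula,
$$\sum_{X\ni B}\bar\omega(X)e^{|X|+\operatorname{diam}X/8}\le\sum_{k\ge1}(C'\delta)^k\frac{k^{k-2}}{(k-1)!}\le\frac19$$
for small $\delta$. Fix such a $\delta$, and take $\rho$ from Proposition 7.

Apply the cluster expansion with $\nu(X)=\bar\omega(X)e^{\operatorname{diam}X/8}$, and let $F_Y$ be the sum of the cluster terms for $\omega$ with union $Y$. The diameter of a cluster is at most the sum of the diameters of its members, which gives (14). Formula (10) completes the proof. ∎

**Proof of Theorem 1.** Take $R\le\rho$. Proposition 8 and Corollary 6(b) show that $S^c(z1_\Lambda,0)\ne0$ and $|\log S^c(z1_\Lambda,0)|\le C|\Lambda|$ for $|z|<R$. By (9), the $n$-th coefficient of $|\Lambda|^{-1}\log S^c(z1_\Lambda,0)$ vanishes for $n\in\mathcal D$. Otherwise it equals
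$$\frac1{n!}\int U_n^{v_c}(0,x_2,\dots,x_n;0)\,\frac{|\Lambda\cap\bigcap_{j\ge2}(\Lambda-x_j)|}{|\Lambda|}\,dx_2\cdots dx_n.$$
By Cauchy's estimate its modulus is at most $CR^{-n}$. The integrand is dominated by $\hat W_{n,\infty}$, so the integral defining $b_n$ converges absolutely and the coefficient tends to $b_n$. All assertions follow. ∎

## 7. Proof of Theorem 3

A Gaussian shift gives
$$\int e^{\Phi(f)}d\mu_{c,g}=e^{\beta(f,v_c*f)/2}\,\frac{S^c(g,\varphi_c)}{S^c(g,0)},\qquad\varphi_c=\beta v_c*f.\tag{15}$$

### Part (a)

*Convergence.* Put $\|f\|_*=\sup(1+|x|)^3(|f|+|\nabla f|)$. Since $0\le v_c\le v$, we have $\|\varphi_c\|_*\le C\|f\|_*$. Also $F_Y(g,\varphi)=F_Y(g,\chi_Y\varphi)$. For small $\|\varphi\|_*$, the Schwarz lemma and (14) give
$$\sum_Y|F_Y(g,\varphi)-F_Y(g,0)|\le4\sum_Y\|F_Y\|\sum_{p\in V(Y)}\|\chi_p\varphi\|_{C^1}\le C\|\varphi\|_*.$$
Thus, for $g=z1_\Omega$, the logarithm of the right side of (15) is holomorphic and uniformly bounded on $\{|z|<R,\ \|f\|_*<\varepsilon_1\}$, for some $\varepsilon_1>0$.

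For $n\ge1$, its $n$-th coefficient in $z$ is
$$\frac1{n!}\int_{\Omega^n}\big[U_n^{v_c}(x;\varphi_c)-U_n^{v_c}(x;0)\big]dx.$$
By (4) and the Schwarz lemma, the integrand is bounded by
$$C_nW_{I,\infty}(x)\Big(\max_j|\varphi_c(x_j)|+[\varphi_c]\Big)\le C_nW_{I,\infty}(x)\sum_j(1+|x_j|)^{-3}.$$
This is integrable by (3). Hence the logarithm converges to
$$\frac\beta2(f,v*f)+\sum_{n\ge1}\frac{z^n}{n!}\int\big[U_n^v(x;\beta v*f)-U_n^v(x;0)\big]dx.\tag{16}$$

For real $z$, convergence of Laplace transforms near zero gives convergence of finite-dimensional laws and moments. By Cauchy's estimate, the limiting moments are analytic in $|z|<R$ and bounded by $C^kk!\prod_{i\le k}\|f_i\|_*$. Minlos' theorem gives $\mu_z$. The moment bound is the growth condition of [OS]. Euclidean invariance is visible in (16).

*Reflection positivity.* Take $c=a1_{[\varepsilon,\infty)}$ and $\Omega=\{|x^1|\ge\varepsilon,\ |x|\le1/\varepsilon\}$, and let $\Theta$ be the reflection in $x^1=0$. Since $v_c=v$ at distances at least $\varepsilon$, the kernel $v_c(x-\Theta y)=v(x-\Theta y)$ is positive definite on $\{x^1\ge\varepsilon\}$. The Gaussian measure is therefore reflection positive for functionals of the field in that half-plane.

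The interaction weight has the form $F\cdot\Theta F$ with $F$ such a functional, so it preserves this property. Letting $\varepsilon\to0$ proves reflection positivity of $\mu_z$.

*Mass gap.* Let $f_1,\dots,f_k\in C_c^\infty$ with $k\ge2$, and put $\varphi_i=\beta v_c*f_i$. By (15), the joint cumulant of the $\Phi(f_i)$ is
$$1_{k=2}\,\beta(f_1,v_c*f_2)+\sum_YD^kF_Y(g,0)(\chi_Y\varphi_1,\dots,\chi_Y\varphi_k).$$
With $d_i=\operatorname{dist}(Y,\operatorname{supp}f_i)$, we have $\|\chi_Y\varphi_i\|_{C^1}\le C\|f_i\|_{C^1}e^{-d_i/2}$. If the supports of $f_1$ and $f_2$ are at distance $d$, then $d\le d_1+\operatorname{diam}Y+d_2$. By Cauchy's estimate and (14), the sum over $Y$ is at most
$$C_ke^{-d/8}\prod_i\|f_i\|_{C^1}\sum_Be^{-3\operatorname{dist}(B,\operatorname{supp}f_1)/8}.$$
The Gaussian term obeys the same bound. This passes to the limit and gives exponential clustering of all polynomial observables at rate $1/8$. The reconstructed theory thus has a unique vacuum and a mass gap.

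*Non-Gaussianity.* By (16), the fourth cumulant of $\Phi(f)$ is $2z\int(\beta v*f)^4+O(z^2)$. Fix a real $f\ne0$. After decreasing $R$, this is nonzero for $0<|z|<R$.

### Part (b)

Fix a bounded $g\ge0$ supported in $\Lambda$. We first bound $S^c(g,0)$ below, uniformly in $c$. Choose $r$ as in §5, with $\delta$ small.

For real $\varphi$ we have $S_r(g,\varphi)>0$. If moreover $\sup_\Lambda|\nabla\varphi|\le1/r$, then $|K_r(X)|\le(e\delta)^{|X|}$ for $X\subset\Lambda$. The cluster expansion for connected sets then gives $S_r(g,\varphi)\ge e^{-|\Lambda|/r^2}$. By (10),
$$S^c(g,0)\ge e^{-|P_\infty(g)-P_r(g)|-|\Lambda|/r^2}\ \mathbb P\Big(\sup_\Lambda|\nabla\zeta_{r,\infty}|\le1/r\Big).$$
By Anderson's inequality, the probability is at least its value for $c=a$. That value is positive, since a centred Gaussian measure on a separable Banach space charges every ball about zero.

By §5 and (15), $\mu_{c,g}$ therefore converges to a measure $\mu_g$ as $c\to a$. For $g\ge0$ and real $\varphi$, the definition of $Z^c$ gives $|Z^c(g,\varphi)|\le Z^c(g,0)$. Hence, for real $f$,
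$$\int e^{\Phi(f)}d\mu_g\le e^{\beta(f,v*f)/2}.\tag{17}$$

We take the volume limit as in Fröhlich and Park [FP]. Their Ginibre inequality states that $\cos\Phi(f)$ and $\cos\Phi(x)$ have nonnegative covariance under $\mu_{c,g}$ when $g\ge0$. Since the measures are even, the characteristic functional $\int\cos\Phi(f)\,d\mu_g$ increases with $g$.

As $\Omega\uparrow\mathbb R^2$, the characteristic functional of $\mu_{z1_\Omega}$ thus converges to its supremum over all bounded sets. This supremum is Euclidean invariant. The bound (17) gives continuity of the limit, convergence of moments and the OS growth condition.

For a centred disc $\Omega$, reflection positivity follows as in (a): remove the strip $|x^1|<\varepsilon$ and use the last sentence of §5. It persists in the volume limit. ∎
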